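\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand\FF{{\mathbb F}}
\newcommand\TT{{\mathbb T}}
\newcommand\DD{{\mathbb D}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand{\Fq}{\FF_{\!q}}
\newcommand{\CI}{{\mathbb C}_\infty}
\newcommand{\KI}{K_\infty}
\newcommand{\KIsep}{\KI^{\rm sep}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bv}{\mathbf{v}}
\newcommand\pitilde{\tilde{\pi}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}

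\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Ax--Schanuel for Frobenius structures]{An Ax--Schanuel theorem for Frobenius structures, periods and their hyperderivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study iterative connections in characteristic $p$ which come from a Frobenius structure. The main theorem is the Ax--Schanuel inequality for their horizontal sections. It holds for every $p$ and every Galois group, and it needs no separability hypothesis. In particular, it applies to the periods of every algebraic family of Anderson $t$-motives. We deduce it from an arithmetic inequality which extends Papanikolas' theorem from algebraic points to arbitrary analytic subvarieties, over any finitely generated field and at any divisorial place. As an application, we obtain a Schanuel inequality for the Carlitz exponential which includes all hyperderivatives.
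\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

An Ax--Schanuel theorem bounds from below the transcendence degree of the periods of an algebraic family after restriction to an analytic subvariety of the base. Such theorems are the functional input in most work on unlikely intersections. Over the complex numbers, they are known for the exponential function \cite{Ax}, for Shimura varieties \cite{MPT}, and for the periods of arbitrary families of varieties \cite{BT}.

For Anderson $t$-motives, much is known about a single motive over the algebraic closure $\bar{K}$ of $K=\Fq(\theta)$, and far less about families. The following results are our starting point.

\begin{thm*}
\begin{enumerate}
\item (Papanikolas, see \cite[Thm.~5.2.2]{Pap}, building on \cite{ABP})\\
If $\Psi$ is a rigid analytic trivialization of a dual $t$-motive over $\bar{K}$, then $\trdeg_{\bar{K}}\bar{K}(\Psi(\theta))=\trdeg_{\bar{K}(t)}\bar{K}(t)(\Psi)$.
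\item (Maurischat, see \cite[Thm.~2.1]{Mau22})\\
There is no algebraic relation over $K$ among the hyperderivatives $\partial_\theta^{(n)}\pitilde$, $n\geq 0$, of the Carlitz period.
\item (Binyamini--Novikov--Saettone, see \cite[Thm.~A]{BNS})\\
For odd $q$, the Drinfeld $j$-function satisfies the Ax--Schanuel theorem with derivatives.
\end{enumerate}
\end{thm*}

Part (2) has been extended to Drinfeld modules and to certain Anderson modules, always over algebraic extensions of $K$ (see \cite{Nam}, \cite{MN}). The proof of (3) follows the differential method of \cite{BCFN}. That method needs the Galois group to be sparse, a property which in characteristic $p$ fails already for $\mathbb{G}_a^2$. Kowalski \cite{Kow} has proved a multiplicative Ax--Schanuel inequality, and discusses Drinfeld exponentials in \cite[\S 6]{Kow}. He also reports on a preprint of Todorov about Drinfeld exponentials and quasi-periodic functions. We have not seen that preprint, and for Drinfeld modules it may overlap with our last two sections.

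We prove the Ax--Schanuel theorem for all families at once, using only their Frobenius structure. Let $k\supseteq\Fq$ be an algebraically closed field, let $W=(W_1,\ldots,W_r)$ be indeterminates, and let $\Phi\in\GL_m(k(W))$. If $a\in k^r$ and $\Phi$ is defined and invertible at $a,a^q,a^{q^2},\ldots$, then
\[ Y_a=\lim_{j\to\infty}\Phi(W)\Phi(W^q)\cdots\Phi(W^{q^j})\cdot\Phi(a^{q^j})^{-1}\cdots\Phi(a^q)^{-1}\Phi(a)^{-1} \]
exists in $\GL_m(k\ps{W-a})$. It is a fundamental solution matrix of an iterative connection which does not depend on $a$. Let $G_S$ denote the Galois group of the restriction of this connection to a subvariety $S$.

\begin{thm} (see Theorem~\ref{thm:AS})\\
Let $U$ be an irreducible formal subvariety of $\mathbb{A}^r_k$ at $a$, and let $S$ be its Zariski closure. Then
\[ \trdeg_k k\bigl(W|_U,\,Y_a|_U\bigr)\ \geq\ \dim U+\dim G_S. \]
\end{thm}

This is the analog of the theorem of Bakker and Tsimerman \cite{BT}. It covers the periods of every family of $t$-motives and their hyperderivatives (Section~\ref{sec:motives}). For iterative connections without a Frobenius structure, the inequality can fail (Example~\ref{ex:counter}). The exceptional subvarieties are described here by their Galois groups. We do not classify them in moduli-theoretic terms, as \cite{BNS} does for the $j$-function.

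Although the statement is geometric, our proof is arithmetic. Let $K$ now be a finitely generated field over $\Fq$ with a divisorial place $v$, and let $\psi\in K\ps{W}^m$ solve a linear difference equation for $W\mapsto W^q$. To an analytic subvariety $U$ of the open unit polydisc over $K_v$ we attach a number $n(U)$. For $t$-motives, it is the transcendence degree of the rigid analytic trivialization as a function of $t$. (See Definitions~\ref{def:system} and~\ref{def:nU}.)

\begin{thm} (see Theorem~\ref{thm:arith})\\
If $U$ is regular for the difference equation, then
\[ \trdeg_K K\bigl(W|_U,\,\psi|_U\bigr)\ \geq\ \dim U+n(U). \]
\end{thm}

For $K=\Fq(\theta)$, $v=\infty$ and an algebraic point $U$, this is the lower bound in Papanikolas' theorem. In general, it combines an Ax--Schanuel inequality with the analog of Andr\'e's generalized period conjecture \cite[\S 23.4]{And}. The freedom in $K$, $v$ and $U$ is needed for the first theorem, which we obtain by applying the second one to a large number of copies of an intersection.

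The main tool is a zero estimate which is uniform in the parameters (Proposition~\ref{prop:zero}). As in Bautin's method (see \cite{FY}), we study the ideal generated by the coefficients of an auxiliary function. We bound its Rees valuations by using that the solutions become algebraic functions when the coefficients of the equation are specialized to a finite field. The rest is a comparison of two dimensions, for which we count values of a valuation as one does for Okounkov bodies (see \cite{LM}).

Finally, we return to the Carlitz module $C$ over $K=\Fq(\theta)$.

\begin{thm} (see Theorem~\ref{thm:carlitz})\\
Let $u_1,\ldots,u_l\in\KIsep$ be linearly independent over $K$, and let $n\geq 0$. Then the elements $\partial_\theta^{(j)}u_i$ and $\partial_\theta^{(j)}\exp_C(u_i)$, for $1\leq i\leq l$ and $0\leq j\leq n$, generate a field of transcendence degree at least $(n+1)l$ over $K$.
\end{thm}

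The case $l=1$, $u_1=\pitilde$ is Maurischat's theorem. The pair $(\pitilde,1)$ shows that $\pitilde$, $\exp_C(1)$ and all their hyperderivatives are algebraically independent.

\medskip

Section~\ref{sec:basics} contains the notation and some elementary bounds. We prove the arithmetic inequality in Section~\ref{sec:arith} and the Ax--Schanuel theorem in Section~\ref{sec:AS}. Both are translated to $t$-motives in Section~\ref{sec:motives}, and Section~\ref{sec:carlitz} treats the Carlitz exponential.

\section{Notation and basic estimates}\label{sec:basics}

\subsection{Rings and fields}

Let $q$ be a power of the prime $p$. Up to Section~\ref{sec:AS}, we use the following notation.

\medskip
\noindent\begin{tabular}{p{1.2cm}p{10.6cm}}
$\FF$ & an algebraic closure of $\Fq$,\\
$K$ & a finitely generated extension of $\Fq$ of transcendence degree $s\geq 1$, in which $\Fq$ is algebraically closed,\\
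$v$ & a divisorial place of $K$, i.e.~a discrete valuation whose residue field has transcendence degree $s-1$ (and hence is finitely generated),\\
$K_v$ & the completion of $K$ at $v$, with absolute value $|\cdot|$,\\
$B$ & an $\Fq$-subalgebra of $K$ with fraction field $K$ and a fixed finite set of generators,\\
$B_D$ & the $\Fq$-span of the monomials of degree $\leq D$ in these generators,\\
$(b_l)$ & an $\Fq$-basis of $B$ containing a basis of each $B_D$,\\
$\deg b_l$ & the least integer $D$ with $b_l\in B_D$,\\
$\fm$ & the maximal ideal of $\FF\ps{W}$, where $W=(W_1,\ldots,W_r)$.
\end{tabular}
\medskip

The absolute value of a tuple is the maximum over its entries. The letter $C$ denotes positive constants which may change from line to line. They depend on the fixed data, but never on the degrees $D,H,N$ or on the polynomials under consideration.

\begin{lem}\label{lem:degrees}
Let $F=k_0(x)$ be a field generated over a field $k_0$ by a finite tuple $x$, and let $z=(z_1,\ldots,z_f)$ be a transcendence basis of $F/k_0$.
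\begin{enumerate}
\item Let $\beta\neq 0$ be a polynomial of degree $\leq D$ in $x$, where $D\geq 1$. Then $\sum_{i=0}^{[F:k_0(z)]}a_i\beta^i=0$ for some $a_i\in k_0[z]$ of degree $\leq CD$ with $a_0\neq 0$.
\item Let $x'$ be a finite tuple of transcendence degree $f'$ over $F$, and $H\geq N\geq 1$. The polynomials of degree $\leq H$ in $x$ and $\leq N$ in $x'$ span a $k_0$-subspace of $F(x')$ of dimension at most $CH^fN^{f'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a basis of $F$ over $k_0(z)$. The entries of $x$ act by matrices with a common denominator $g\in k_0[z]$. So $g^D\beta$ acts by a matrix of polynomials of degree $\leq CD$, and its characteristic polynomial gives the equation.

(2) Let $z'$ be a transcendence basis of $F(x')/F$. Multiplying the basis above with a basis of $F(x')$ over $F(z')$, we get a basis of $F(x')$ over $k_0(z,z')$ in which the entries of $x$ act by matrices over $k_0(z)$. After multiplication by one common denominator, all elements in question act by matrices of polynomials of degree $\leq CH$ in $z$ and $\leq CN$ in $z'$.
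\end{proof}

By a \emph{finite point} we mean a homomorphism of $\Fq$-algebras $\zeta:B\to\FF$. Its \emph{size} is the cardinality of the finite field $\zeta(B)$.

\begin{lem}\label{lem:points}
For $D\geq 2$, the finite points of size $\leq D^C$ span the dual of the $\FF$-vector space $B_D\otimes\FF$.
\end{lem}

\begin{proof}
Choose $z_1,\ldots,z_s\in B$ such that $B$ is finite over $\Fq[z]$, and let $0\neq\beta\in B_D\otimes\FF$. By Lemma~\ref{lem:degrees}(1) for the field $K\otimes\FF$, the element $\beta$ divides a non-zero $a_0\in\FF[z]$ of degree $\leq CD$. If $q^j$ is the least power of $q$ exceeding this bound, then $a_0$ is non-zero at some point of $\FF_{\!q^j}^s$. A finite point above it has size $\leq q^{Cj}$ and does not annihilate $\beta$.
\end{proof}

\subsection{Frobenius structures and iterative connections}\label{sub:frob}

For a power series or a rational function $f$ in $W$, we put $f^{(j)}=f(W_1^{q^j},\ldots,W_r^{q^j})$. The coefficients are not changed. For a square matrix $\Phi$, we put
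\[ \Phi_j=\Phi\,\Phi^{(1)}\cdots\Phi^{(j-1)}. \]

Let $k\supseteq\Fq$ be a field and $\Phi=d^{-1}M\in\GL_m(k(W))$, where $d\in k[W]$ and $M\in\Mat_m(k[W])$. Put $\Delta=d\cdot\det M$. A point $a$ with coordinates in an extension of $k$ is called \emph{regular} if $\Delta^{(j)}(a)\neq 0$ for all $j\geq 0$. In that case, $\Phi^{(j)}$ is an invertible matrix of power series in the $(W_i-a_i)^{q^j}$. Hence the limit
\[ Y_a=\lim_{j\to\infty}\Phi_j(W)\Phi_j(a)^{-1} \]
exists. It is characterized by $Y_a(a)=1$ and the following property:
\begin{equation}\label{eq:horizontal}
\text{for all } j,\quad \Phi_j^{-1}Y_a \text{ is a power series in the } (W_i-a_i)^{q^j}.
\end{equation}
Therefore $\partial(Y_a)=\partial(\Phi_j)\Phi_j^{-1}Y_a$ for every hyperdifferential operator $\partial$ in $W$ of order less than $q^j$. These equations define the \emph{iterative connection of $\Phi$} (cf.~\cite{MvdP}; for the Carlitz motive this computation is \cite[Lemma~2.2]{Mau22}). Replacing $(q,\Phi)$ by $(q^j,\Phi_j)$ changes neither the regular points nor the $Y_a$.

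Let $k$ be algebraically closed, and let $S\subseteq\mathbb{A}^r_k$ be an irreducible subvariety containing a regular point $a\in k^r$. The connection restricts to $k(S)$. The restriction of $Y_a$ to any formal branch of $S$ at $a$ generates an extension of $k(S)$ without new constants, i.e.~a Picard--Vessiot field. We use two standard facts (see \cite{MvdP} and \cite[\S\S 10--11]{Mau10}). The locus over $k(S)$ of this solution matrix is a torsor under a closed subgroup scheme $G_S\subseteq\GL_{m,k}$ acting from the right. Up to conjugation, this \emph{Galois group} depends neither on $a$ nor on the branch. Since transcendence degrees of power series are unchanged by an extension of the constants,
\begin{equation}\label{eq:dimG}
\dim G_S=\trdeg_{k'(S)}k'(S)\bigl(Y_b|_S\bigr)
\end{equation}
for every field $k'\supseteq k$ and every smooth regular point $b\in S(k')$.

\subsection{Frobenius systems and their values}\label{sub:systems}

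\begin{defn}\label{def:system}
A \emph{Frobenius system} over $K$ is a vector $\psi\in K\ps{W}^m$ together with an equation
\[ d\cdot\psi=M\psi^{(1)},\qquad d\in K[W],\quad M\in\Mat_m(K[W]), \]
where $d(0)=1$ and $\det M(0)\neq 0$. As before, $\Delta=d\cdot\det M$.
\end{defn}

Given such a system, we choose $B$ so that it contains $\det M(0)^{-1}$, the entries of $\psi(0)$, and the coefficients of $d$ and $M$. We remove the denominator by putting
\[ \varphi_0=\prod_{j\geq 0}d^{(j)},\qquad \varphi=\begin{pmatrix}\varphi_0\\ \varphi_0\psi\end{pmatrix},\qquad \tilde{M}=\begin{pmatrix}d&0\\0&M\end{pmatrix}. \]
Then $\varphi=\tilde{M}_j\varphi^{(j)}$ for all $j$, and $\varphi$ has entries in $B\ps{W}$.

Every $R\in B\ps{W}$ has a unique expansion
\[ R=\sum_l b_l\,c_l\qquad\text{with } c_l=c_l(R)\in\Fq\ps{W}. \]
For a finite point $\zeta$, we write $R_\zeta=\sum_l\zeta(b_l)c_l\in\FF\ps{W}$.

\begin{lem}\label{lem:growth}
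\begin{enumerate}
\item Let $R$ be a polynomial of degree $\leq N$ in $\varphi$ with coefficients in $B_N\otimes\Fq[W]$. Then $c_l(R)\in\fm^{\mu+1}$ whenever $\deg b_l>CN\log(\mu+2)$.
\item Let $\zeta$ be a finite point of size $Q$. There is $\delta_\zeta\in\FF_{\!Q}[W]$ with $\delta_\zeta(0)\neq 0$ such that each $\delta_\zeta\cdot\varphi_{i,\zeta}^Q$ is a linear form in $\varphi_\zeta$ with coefficients in $\FF_{\!Q}[W]$. These coefficients and $\delta_\zeta$ have degree $\leq CQ$. In particular, the entries of $\varphi_\zeta$ are integral over $\FF_{\!Q}[W,\delta_\zeta^{-1}]$.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors $\varphi$ and $\tilde{M}_j\varphi(0)$ agree in degrees less than $q^j$. So the coefficients of $\varphi$ in these degrees lie in $B_{C(j+1)}$, which gives (1). If $Q=q^j$, then $\varphi_{i,\zeta}^{(j)}=\varphi_{i,\zeta}^Q$, and (2) is Cramer's rule with $\delta_\zeta=\det(\tilde{M}_j)_\zeta$.
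\end{proof}

Let $\DD$ be a closed polydisc over $K_v$ with center $a\in K^r$ and radius $|\varpi|$, where $\varpi\in K^\times$ and $|a|,|\varpi|<1$. An \emph{analytic subvariety} $U$ is given by a prime ideal $\fp$ of the Tate algebra $\cO(\DD)$. We write $\cA=\cO(\DD)/\fp$, and $w$ for the image of $W$ in $\cA$. We call $U$ \emph{regular} if $\Delta^{(j)}(w)\neq 0$ for all $j\geq 0$.

\begin{lem}\label{lem:gauss}
Let $e=\dim U$. There are $y_1,\ldots,y_e\in K[w]$ and a discrete absolute value on $\Frac\cA$ extending that of $K_v$, with the following properties. The absolute value is continuous on $\cA$, it is the Gauss norm on the rational function field $K(y)$, and its residue field is finite over that of $K(y)$.
\end{lem}

\begin{proof}
By Noether normalization \cite[\S 6.1.2]{BGR}, $\cA$ is a finite extension of a Tate algebra $K_v\langle y_1,\ldots,y_e\rangle$. The coordinate changes used there have the form $X_i\mapsto X_i+X_n^{c_i}$. So the $y_i$ can be taken to be polynomials over $\FF_{\!p}$ in $(w-a)/\varpi$. Now extend the Gauss norm to the finite extension $\Frac\cA$ of $\Frac K_v\langle y\rangle$. It is continuous on $\cA$, because $\cA$ is a finite $K_v\langle y\rangle$-module.
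\end{proof}

Let $\TT_\cA=B\hat{\otimes}_{\Fq}\cA$ be the ring of series $\sum_l b_l\otimes a_l$ with $a_l\to 0$ in $\cA$. It is a domain. Indeed, $B$ is geometrically integral over $\Fq$, so $\max_l|a_l|$ is a multiplicative norm. A series $R\in B[W,\varphi]$, or a twist of it, can be restricted to $U$ in two ways:
\[ R[w]=\sum_l b_l\otimes c_l(w)\in\TT_\cA,\qquad R(w)=\sum_l b_l\,c_l(w)\in\cA. \]
The second sum converges by Lemma~\ref{lem:growth}(1), since $|b_l|\leq C^{\deg b_l}$. Both maps are ring homomorphisms. If $B=\Fq[\theta]$ and $t=\theta\otimes 1$, then $R[w]$ is an entire function of $t$, and $R(w)$ is its value at $t=\theta$.

The element $\varphi_0[w]$ is a unit, and $\varphi_0(w)\neq 0$ for regular $U$. Dividing by them, we obtain $\psi[w]$ over $\TT_\cA$ and $\psi(w)$ over $\Frac\cA$.

\begin{defn}\label{def:nU}
We denote by $n(U)$ the transcendence degree of $\psi[w]$ over the subring $B\otimes K[w]$ of $\TT_\cA$.
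\end{defn}

\section{Transcendence on analytic subvarieties}\label{sec:arith}

\begin{thm}\label{thm:arith}
Let $\psi$ be a Frobenius system over $K$, and let $U$ be a regular analytic subvariety. Then
\[ \trdeg_K K\bigl(w,\psi(w)\bigr)\ \geq\ \dim U+n(U). \]
\end{thm}

The proof occupies this section. For $N\geq 2$, let $\cV_N\subseteq B\ps{W}$ be the $\Fq$-span of the products
\[ b\cdot W^{\mathbf{i}}\cdot\varphi^{\mathbf{j}}\qquad\text{with } b\in B_N,\quad |\mathbf{i}|\leq N,\quad |\mathbf{j}|=N. \]
We begin with the zero estimate.

\begin{prop}\label{prop:zero}
There is a constant $C_0$ with the following property. Let $R=\sum b_lc_l\in\cV_N$, and let $I\subseteq\FF\ps{W}$ be the ideal generated by all $c_l$. If $\deg b_l>C_0N\log N$, then $c_l$ is integral over the ideal $\fm^{\deg b_l}I$. Consequently,
\begin{equation}\label{eq:zero}
|c_l(w)|\leq|w|^{\deg b_l}\cdot\max_i|c_i(w)|
\end{equation}
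for these $l$, and for every point $w$ with $|w|<1$ in a complete valued field containing $\FF$.
\end{prop}

\begin{proof}
We may assume $I\neq 0$. Let $\mathcal{Y}$ be the normalization of the blow-up of $\operatorname{Spec}\FF\ps{W}$ along $\fm I$. It is finite over the blow-up, and both $\fm$ and $I$ become invertible on it. Let $\nu$ be the valuation of a prime divisor of $\mathcal{Y}$ with $\nu(\fm)>0$, and put $\lambda=\nu(I)/\nu(\fm)$. We claim that
\begin{equation}\label{eq:lambda}
\lambda\leq N^{C}.
\end{equation}

Number the variables so that $\nu(W_1)=\nu(\fm)$, and choose $l_0$ with $\nu(c_{l_0})=\nu(I)$. By the dimension formula \cite[Thm.~15.6]{Mat}, the residue field $\kappa$ of $\nu$ has transcendence degree $r-1$ over $\FF$. By construction, it is algebraic over the field generated by the residues of the $W_i/W_1$ and the residues $\bar{c}_l$ of the $c_l/c_{l_0}$.

By Lemma~\ref{lem:growth}(1), there is an integer $D$ with $2\leq D\leq CN\log(\lambda+2)$ such that $c_l\in\fm^{\lfloor\lambda\rfloor+1}$ whenever $\deg b_l>D$. All elements of this ideal have value greater than $\nu(I)$. So $\bar{c}_l=0$ for these $l$, and for every finite point $\zeta$ the quotient $R_\zeta/c_{l_0}$ has the residue
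\[ \sum_{\deg b_l\leq D}\zeta(b_l)\,\bar{c}_l. \]
By Lemma~\ref{lem:points}, these residues span the same $\FF$-vector space as the $\bar{c}_l$, even if we only use points $\zeta$ of size at most $Q:=D^C$. Hence, after renumbering the variables, we find $r+1$ elements
\begin{equation}\label{eq:elements}
W_1,\ldots,W_\alpha,\ R_{\zeta_1},\ldots,R_{\zeta_\beta}\qquad(\alpha,\beta\geq 1,\quad \alpha+\beta=r+1)
\end{equation}
with the following properties. The $\zeta_i$ have size at most $Q$. The listed $W_i$ have value $\nu(\fm)$, and the $R_{\zeta_i}$ have value $\nu(I)$. The residues of the $r-1$ quotients $W_i/W_1$ and $R_{\zeta_i}/R_{\zeta_1}$ with $i\geq 2$ form a transcendence basis of $\kappa$.

The elements \eqref{eq:elements} satisfy an algebraic relation of small degree. To see this, take a monomial of degree $\leq H$ in them, and multiply it by $(\delta_{\zeta_1}\cdots\delta_{\zeta_\beta})^{NH}$. Each application of the equations in Lemma~\ref{lem:growth}(2) lowers the degree in the $\varphi_{\zeta_i}$, which is at most $NH$ at the start. So the product is a polynomial of degree $\leq CQNH$ in $W$ and of degree less than $Q$ in each entry of each $\varphi_{\zeta_i}$. These polynomials span an $\FF$-vector space of dimension at most $Q^{r(m+1)}(CQNH)^r$. On the other hand, there are at least $H^{r+1}/(r+1)!$ monomials. Therefore there is a non-zero relation over $\FF$ of degree $H\leq(ND)^C$.

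Split this relation into its parts of degree $i$ in $W_1,\ldots,W_\alpha$ and degree $j$ in $R_{\zeta_1},\ldots,R_{\zeta_\beta}$. Since the residues are algebraically independent, a non-zero part has value exactly $i\nu(\fm)+j\nu(I)$. Two different parts must have the same value. Thus $\lambda=(i-i')/(j'-j)$ with $0\leq i,i'\leq H$ and $j\neq j'$, and
\[ \lambda\leq H\leq\bigl(CN^2\log(\lambda+2)\bigr)^C. \]
This implies \eqref{eq:lambda}.

Now let $\deg b_l>C_0N\log N$. If $C_0$ is large enough, then by Lemma~\ref{lem:growth}(1) the order of $c_l$ is at least $\deg b_l+N^C$, with the constant of \eqref{eq:lambda}. Hence $\nu(c_l)\geq\nu(\fm^{\deg b_l}I)$ for all $\nu$ as above. For the prime divisors with $\nu(\fm)=0$ the same inequality holds, because $c_l\in I$. As $\mathcal{Y}$ is normal, $c_l$ is a section of $\fm^{\deg b_l}I\cO_{\mathcal{Y}}$. By the valuative criterion \cite[\S 6.8]{HS}, it is integral over $\fm^{\deg b_l}I$. Evaluating an equation of integral dependence at $w$ gives \eqref{eq:zero}.
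\end{proof}

From now on we are in the situation of Theorem~\ref{thm:arith}. We fix $y=(y_1,\ldots,y_e)$ and the absolute value of Lemma~\ref{lem:gauss}. By continuity, $|w|<1$.

The field $K$ is generated over $\Fq$ by finitely many elements of absolute value less than $1$. We append them to $w$, and regard $\varphi$ as a series in correspondingly more variables. This changes neither side of the inequality, and now
\[ F:=K(w)=\Fq(w). \]
Let $V_N\subseteq\TT_\cA$ be the image of $\cV_N$ under $R\mapsto R[w]$. Since the $c_l$ have coefficients in $\Fq$,
\[ R^{(j)}(w)=\sum_l b_l\,c_l(w)^{q^j}, \]
and this element depends only on $R[w]$.

\begin{lem}\label{lem:injective}
For every large $N$ there is $j$ with $q^j\leq CN\log N$ such that the $\Fq$-linear map
\[ V_N\otimes\Fq[y]_{\leq N}\to\cA,\qquad R[w]\otimes y^{\mathbf{i}}\mapsto y^{\mathbf{i}}R^{(j)}(w) \]
is injective. Here $\Fq[y]_{\leq N}$ denotes the polynomials of degree at most $N$.
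\end{lem}

\begin{proof}
Extend the absolute value to a compositum $E$ of $\Frac\cA$ and $\FF$. It remains discrete, and its residue field is finitely generated over $\FF$ of transcendence degree $h-1$, where $h=s+e$. A system of parameters at a smooth closed point of a model defines a valuation of this residue field with value group $\ZZ^{h-1}$. By composition we obtain a valuation $\bv:E^\times\to\ZZ^h$ with residue field $\FF$ which refines $|\cdot|$.

By Lemma~\ref{lem:gauss}, the subfield $\FF K(y)$ contains elements $z_1,\ldots,z_h$ with linearly independent values. They form a transcendence basis of it. Let $\beta\neq 0$ be a polynomial over $\FF$ of degree $\leq 2D$ in $y$ and the generators of $B$. In the equation of Lemma~\ref{lem:degrees}(1), two non-zero terms have the same value, and the value of each $a_i\neq 0$ is that of one of its monomials. So there are constants $C_1,C_2>1$ with
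\begin{equation}\label{eq:box}
\bv(\beta)\in[-C_1D,C_1D]^h\qquad\text{and}\qquad|\beta|\geq C_2^{-D}.
\end{equation}
Put $D=\lceil C_0N\log N\rceil$, and let $j$ be minimal with $q^j>2C_1D$.

A non-zero element $\sum_{\mathbf{i}}R_{\mathbf{i}}[w]\otimes y^{\mathbf{i}}$ is mapped to
\[ \sum_{\mathbf{i},l}y^{\mathbf{i}}b_l\,c_{\mathbf{i},l}^{\,q^j},\qquad\text{where } c_{\mathbf{i},l}=c_l(R_{\mathbf{i}})(w)\quad\text{and}\quad\gamma:=\max_{\mathbf{i},l}|c_{\mathbf{i},l}|>0. \]
Write this sum as $\Sigma'+\Sigma''$, where $\Sigma'$ contains the terms with $\deg b_l\leq D$. By \eqref{eq:zero}, the maximum $\gamma$ is attained in $\Sigma'$.

The elements $y^{\mathbf{i}}b_l$ in $\Sigma'$ are linearly independent over $\FF$, since $\Fq$ is algebraically closed in $K(y)$. As $\bv$ has residue field $\FF$, their span has a basis $(\beta_i)$ with pairwise distinct values. We can write $\Sigma'=\sum_i\beta_i\gamma_i^{q^j}$, where the $\gamma_i$ arise from the $c_{\mathbf{i},l}$ by an invertible matrix over $\FF$. In particular, $\max|\gamma_i|=\gamma$. By \eqref{eq:box}, the $\bv(\beta_i)$ are distinct modulo $q^j$. So the non-zero terms $\beta_i\gamma_i^{q^j}$ have distinct values, and
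\[ |\Sigma'|=\max_i|\beta_i||\gamma_i|^{q^j}\geq C_2^{-D}\gamma^{q^j}. \]
By \eqref{eq:zero}, a term of $\Sigma''$ has absolute value at most $\bigl(C|w|^{q^j}\bigr)^{\deg b_l}\gamma^{q^j}$. For large $N$ we have $C|w|^{q^j}<C_2^{-1}$, and hence $|\Sigma''|<|\Sigma'|$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:arith}]
Put $f=\trdeg_{\Fq}F$ and $f'=\trdeg_FF(\psi(w))$. The subring of $\TT_\cA$ generated by $B\otimes 1$, $1\otimes w$ and $\psi[w]$ has transcendence degree $s+f+n(U)$ over $\Fq$. So the source of the map in Lemma~\ref{lem:injective} has dimension at least $C^{-1}N^{s+f+n(U)+e}$.

Since $U$ is regular, $\tilde{M}_j(w)$ is invertible over $F$, and $\varphi^{(j)}(w)=\tilde{M}_j(w)^{-1}\varphi(w)$. Multiply the image of the map by $\bigl(\det\tilde{M}_j(w)/\varphi_0(w)\bigr)^N$. The resulting elements are polynomials over $\Fq$ of degree $\leq CNq^j$ in $w$, $y$ and the generators of $B$, and of degree $\leq N$ in $\psi(w)$. Lemma~\ref{lem:degrees}(2) gives
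\[ N^{s+f+n(U)+e}\leq C\,(N^2\log N)^f\,N^{f'} \]
for all large $N$. Hence $n(U)+e\leq(f-s)+f'$, which is the assertion.
\end{proof}

\section{The Ax--Schanuel theorem}\label{sec:AS}

Let $k\supseteq\Fq$ be algebraically closed, and let $\Phi\in\GL_m(k(W))$ be as in Section~\ref{sub:frob}.

\begin{thm}\label{thm:AS}
Let $a\in k^r$ be a regular point, and let $\Lambda$ be the quotient of $k\ps{W-a}$ by a prime ideal. Let $x$ and $y$ be the images of $W$ and $Y_a$ over $\Lambda$, and let $S\subseteq\mathbb{A}^r_k$ be the locus of $x$. Then
\[ \trdeg_kk(x,y)\ \geq\ \dim\Lambda+\dim G_S. \]
\end{thm}

Put $u=\dim\Lambda$ and $L=\Frac\Lambda$, and let $Z$ be the locus of $(x,y)$ over $k$. If $u=0$, then $S$ is a point and there is nothing to prove. So let $u\geq 1$.

The point $x\in L^r$ is regular, because the $\Delta^{(j)}(x)$ are units in $\Lambda$. A generic Taylor series expansion allows us to move from $a$ to this point.

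\begin{lem}\label{lem:taylor}
There is a homomorphism of $k$-algebras $\D:L\to L\ps{X}=L\ps{X_1,\ldots,X_u}$ with $\D(f)|_{X=0}=f$ and the following properties.
\begin{enumerate}
\item After renumbering the variables, $\D(x_i)=x_i+X_i$ for $1\leq i\leq u$.
\item The induced $L$-linear map $L\otimes_kL\to L\ps{X}$ is injective.
\item $\D(y)=Y_x(\D(x))\cdot y$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $\Lambda$ is finite over a power series ring in $u$ variables over $k$. Hence $[L:L^p]=p^u$, and $L$ has a valuation with value group $\ZZ^u$ and residue field $k$. The latter implies $\bigcap_jL^{q^j}=k$. As $L=L^p(x)$, we may assume that $x_1,\ldots,x_u$ is a $p$-basis of $L$. For each $j$, the rule in (1) then defines a homomorphism of $L^{q^j}$-algebras $L\to L[X]/(X_1^{q^j},\ldots,X_u^{q^j})$, which identifies the target with $L\otimes_{L^{q^j}}L$. We let $\D$ be the limit.

For (2), take finitely many elements of $L$ which are linearly independent over $k$. The $L$-vector space spanned by their relations over $L^{q^j}$ decreases with $j$, so it is eventually constant. It is then defined over every $L^{q^j}$, hence over $k$, hence zero.

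By \eqref{eq:horizontal}, the matrix $\Phi_j(x)^{-1}y$ has entries in $L^{q^j}$. So $\D(y)\equiv\Phi_j(\D(x))\Phi_j(x)^{-1}y$ modulo the $X_i^{q^j}$, and (3) follows.
\end{proof}

\subsection{Choice of a field and a place}

Let $k_0\subseteq k$ be a finitely generated extension of $\Fq$ over which $d$, $M$, $S$ and $Z$ are defined, and put $K=k_0(x,y)\subseteq L$. We may replace $(q,\Phi)$ by $(q^j,\Phi_j)$ and adjoin $\FF_{\!q^j}$ to $k_0$. So we can assume that $\Fq$ is algebraically closed in $K$.

Write $\Delta=\sum_i\beta_iP_i$, where $P_i\in\Fq[W]$ and the $\beta_i\in K$ are linearly independent over $\Fq$, hence over $\FF$. We may assume $P_1(x)\neq 0$. Choose a smooth affine model of $K$ on which the entries of $x$ are regular functions and $P_1(x)$ is a unit. Choose a closed point on it, and let $x_0\in\FF^r$ be the value of $x$ there. Then $P_1(x_0^{q^j})\neq 0$ for all $j$, so $x_0$ is a regular point for $\Phi$.

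After enlarging $q$ once more, the closed point is rational. Translation by $x_0\in\Fq^r$ commutes with twisting, so we can assume $x_0=0$. Let $v$ be the order of vanishing at the closed point. This is a divisorial place of $K$, and $|x|<1$.

The matrix $\Psi:=Y_0\in\GL_m(K\ps{W})$ satisfies
\[ \Psi=\Phi\,\Psi^{(1)}\,\Phi(0)^{-1}. \]
After scaling $d$ and $M$, its entries therefore form a Frobenius system over $K$. On a closed polydisc of radius less than $1$ around $x$, the $\Delta^{(j)}$ tend uniformly to $\Delta(0)\neq 0$. Hence all of them are units on a small polydisc $\DD$ with center $x$. On $\DD$, the matrix $\Psi=\Phi_j\Psi^{(j)}\Phi(0)^{-j}$ is analytic, and it is invertible since $\Psi^{(j)}\to 1$. By \eqref{eq:horizontal}, its Taylor series at $x$ is $Y_x\cdot\Psi(x)$. Thus
\begin{equation}\label{eq:g}
\Psi\cdot g=Y_x\cdot y\qquad\text{with } g=\Psi(x)^{-1}y\in\GL_m(K_v).
\end{equation}
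We have no control over the $m^2$ entries of $g$. We make their contribution negligible by taking many copies of everything else.

\subsection{Many copies}

Fix $\mu\geq 1$. Let $\bW=(W^{[1]},\ldots,W^{[\mu]})$ consist of $\mu$ copies of $W$, and put $\bx=(x,\ldots,x)$. The entries of $\Psi(W^{[1]}),\ldots,\Psi(W^{[\mu]})$ form a Frobenius system $\psi$ in the variables $\bW$. We use $B$ and $\varphi$ for this system.

Let $\fq$ be the kernel of the homomorphism of $K$-algebras
\[ K\ps{\bW-\bx}\to L\ps{X^{[1]},\ldots,X^{[\mu]}},\qquad W^{[i]}\mapsto\D(x)|_{X=X^{[i]}}. \]
The three parts of Lemma~\ref{lem:taylor} give the following.
\begin{enumerate}
\item[(a)] The quotient by $\fq$ has dimension at least $\mu u$. Indeed, the map becomes surjective when the constants are extended to $L$, and this extension preserves Hilbert functions.
\item[(b)] $\fq\cap K[\bW]$ is the ideal of $S^\mu$ over $K$.
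\item[(c)] $\fq$ contains $P\bigl(W^{[i]},Y_x(W^{[i]})y\bigr)$ for every $i$ and every polynomial $P$ over $k_0$ which vanishes on $Z$.
\end{enumerate}
Choose a minimal prime $\fq'$ over $\fq K_v\ps{\bW-\bx}$ whose quotient has dimension at least $\mu u$. By flatness, it contracts to $\fq$. Let $U\subseteq\DD^\mu$ be the analytic subvariety defined by $\fp=\fq'\cap\cO(\DD^\mu)$. It is regular. By (c) and \eqref{eq:g}, each pair $(w^{[i]},\Psi(w^{[i]})g)$ is a point of $Z$. Hence
\begin{equation}\label{eq:upper}
\dim U\geq\mu u\qquad\text{and}\qquad\trdeg_KK(w,\psi(w))\leq\mu\dim Z+m^2.
\end{equation}

It remains to estimate $n(U)$. Let $\hat{\cO}$ be the completed local ring of $S^\mu$ over $K_v$ at $\bx$. It is a power series ring over $K_v$, since the generic point $x$ of $S$ is smooth.

\begin{lem}\label{lem:spread}
If $R\in B[\bW,\varphi]$ satisfies $R[w]=0$, then the Taylor series of $R$ at $\bx$ is zero in $\hat{\cO}$.
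\end{lem}

\begin{proof}
The hypothesis says that all $c_l=c_l(R)$ lie in $\fp$. Consider the linear forms $b\mapsto\operatorname{Tr}_{\zeta(B)/\Fq}(\varepsilon\zeta(b))$ on $B$, where $\zeta$ is a finite point and $\varepsilon\in\zeta(B)$. Let $\ell$ be a finite sum of such forms, and put
\[ R_\ell=\sum_l\ell(b_l)c_l\in\Fq\ps{\bW}. \]
Ideals of $\cO(\DD^\mu)$ are closed, so $R_\ell\in\fp$. Further, $R_\ell$ is an $\FF$-linear combination of series $R_\zeta$. By Lemma~\ref{lem:growth}(2), it is integral over $\Fq[\bW,\delta^{-1}]$ for some $\delta\in\Fq[\bW]$ with $\delta(0)\neq 0$. Such a $\delta$ is a unit on $\DD^\mu$. So the image of $R_\ell$ in $\hat{\cO}$ is algebraic over $K[S^\mu]$. If this image were non-zero, it would divide a non-zero element of $K[S^\mu]$. As $R_\ell\in\fq'$, this would contradict (b).

Let $\cA_0$ be the image of $\cO(\DD^\mu)$ in $\hat{\cO}$, with a residue norm $\|\cdot\|$. We have shown that all $R_\ell$ vanish in $\cA_0$. Suppose that $c_{l_0}\neq 0$ in $\cA_0$. Choose $D$ such that $\|c_l\|<\|c_{l_0}\|$ whenever $\deg b_l>D$. By Lemma~\ref{lem:points}, there is a form $\ell$ with $\ell(b_{l_0})=1$ which vanishes on the other $b_l$ in $B_D$. Then $\|R_\ell\|=\|c_{l_0}\|\neq 0$, a contradiction. So all $c_l$ vanish in $\cA_0$, and so does the convergent sum $R=\sum b_lc_l$.
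\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:AS}]
We compare the transcendence degrees over $\Fq$ of two images of $B[\bW,\varphi]$.

The fraction field of the image in $\hat{\cO}$ contains $K$, $\bW$ and the matrices $\Psi(W^{[i]})=Y_x(W^{[i]})\Psi(x)$. Different copies involve independent power series variables. By \eqref{eq:dimG}, this image has transcendence degree at least $s+\mu\dim S+\mu\dim G_S$.

The image in $\TT_\cA$ is contained in the ring generated by $B\otimes K[w]$, $\psi[w]$ and $\varphi_0[w]$. By (b), it has transcendence degree at most $2s+\mu\dim S+n(U)+1$.

By Lemma~\ref{lem:spread}, the first image is a quotient of the second. Therefore $n(U)\geq\mu\dim G_S-s-1$. Theorem~\ref{thm:arith} and \eqref{eq:upper} now give
\[ \mu\dim Z+m^2\ \geq\ \mu u+\mu\dim G_S-s-1. \]
Since $m$ and $s$ do not depend on $\mu$, we conclude that $\dim Z\geq u+\dim G_S$.
\end{proof}

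\subsection{Atypical intersections and period maps}

We record the two forms in which such a theorem is usually applied.

\begin{cor}
Let $T\subseteq\mathbb{A}^r_k$ be an irreducible subvariety, $a\in T(k)$ a regular point, and $Z\subseteq T\times\GL_m$ a closed subvariety. Let $U$ be a formal irreducible component of the intersection of $Z$ with the graph of $Y_a$. If $\dim U>\dim Z-\dim G_T$, then the projection of $U$ lies in a subvariety $S\subsetneq T$ with $\dim G_S<\dim G_T$.
\end{cor}

\begin{proof}
Let $S$ be the Zariski closure of the projection. By Theorem~\ref{thm:AS}, $\dim G_S\leq\dim Z-\dim U$.
\end{proof}

\begin{cor}
In the situation of Theorem~\ref{thm:AS}, embed $G_S$ in $\GL_m$ by means of a formal branch of $S$ which contains $\operatorname{Spf}\Lambda$. Let $\eta$ be a morphism from $S$ to a variety with a $\GL_m$-action, and put $\pi=y^{-1}\eta(x)$. Then
\[ \trdeg_kk(x,\pi)\ \geq\ \dim\Lambda+\dim(G_S\cdot\pi). \]
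\end{cor}

\begin{proof}
The matrix $y$ is a point of the $G_S$-torsor over $k(S)=k(x)$ attached to the branch. On this torsor, the fiber of $Y\mapsto Y^{-1}\eta(x)$ over $\pi$ has dimension $\dim G_S-\dim(G_S\cdot\pi)$. This bounds the transcendence degree of $y$ over $k(x,\pi)$.
\end{proof}

If $\eta$ is the Hodge filtration of a family of $t$-motives, then $\pi$ is the period map.

\begin{exmp}\label{ex:counter}
The Frobenius structure cannot be omitted. Let $\alpha\in\ZZ_p^\times$ be irrational. The series $y_1=(1+W_1)^\alpha$ and $y_2=(1+W_2)^{1/\alpha}$ solve an iterative connection with Galois group $\mathbb{G}_m^2$. The formal curve $1+W_2=y_1$ is Zariski dense in the plane, and $y_2=1+W_1$ on it. So the transcendence degree on this curve is $2$ instead of $3$.
\end{exmp}

\section{Periods of families of $t$-motives}\label{sec:motives}

From now on, $K=\Fq(\theta)$ and $\KI=\Fq\ls{1/\theta}$, and $\CI$ is the completion of an algebraic closure of $\KI$. For a series $f$ in $t$, the twist $f^{(j)}$ raises the coefficients to the power $q^j$. This is compatible with our earlier notation, as $R^{(j)}[w]=R[w]^{(j)}$.

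We describe a $t$-motive of rank $m$ over a $K$-algebra $A$ by a matrix $\Theta\in\Mat_m(A[t])$ whose determinant is a unit of $A$ times a power of $t-\theta^q$. For a dual $t$-motive as in \cite{Pap}, it is the first twist of the matrix of $\sigma$. A rigid analytic trivialization is an invertible matrix $\Psi$ over the Tate algebra in $t$ with
\[ \Psi=\Theta\,\Psi^{(1)}. \]
This recursion forces $\Psi$ to be entire in $t$ (cf.~\cite[Prop.~3.1.3]{ABP}), and $\Psi(\theta)$ is the period matrix, up to inversion. For $\Theta=t-\theta^q$, a solution is
\[ \Omega=(-\theta)^{-q/(q-1)}\prod_{j\geq 1}\bigl(1-t/\theta^{q^j}\bigr),\qquad\text{with } \Omega(\theta)=-1/\pitilde. \]
Over a field, $\det\Psi$ is a non-zero constant times a power of $\Omega$. So $\Psi(\theta)$ is indeed invertible.

Let $S$ be an irreducible affine variety over $\CI$, and let $\Theta$ be a $t$-motive over $\cO(S)$. Embed $S$ in $\mathbb{A}^r$ so that all coefficients of $\Theta$ are among the coordinates. Then $\Theta$ is the restriction of a matrix $\Theta(t,W)$ over $\Fq[t,W]$. We put $\Phi=\Theta(\theta,W)$. Every point of $S$ is regular, because $\theta\neq\theta^{q^{j+1}}$. The iterative connection of $\Phi$ on $S$ is the \emph{Gauss--Manin connection} of the family, and $G_S$ denotes its Galois group.

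\begin{thm}\label{thm:families}
Let $U$ be an irreducible closed analytic subvariety of an affinoid domain in $S^{\rm an}$, and assume that $U$ is Zariski dense in $S$. If $\Psi$ is a rigid analytic trivialization of $\Theta$ over $U$, then
\[ \trdeg_{\CI}\CI(S)\bigl(\Psi(\theta)\bigr)\ \geq\ \dim U+\dim G_S. \]
\end{thm}

\begin{proof}
Choose $a\in U(\CI)$, and let $\Lambda$ be the quotient of the completed local ring of $U$ at $a$ by a minimal prime. Then $\cO(U)\subseteq\Lambda$ and $\dim\Lambda=\dim U$. We have $\Psi(\theta)=\Phi_j\cdot\Psi^{(j)}(\theta)$. The coefficients of $\Psi^{(j)}$ are $q^j$-th powers, so the last factor is constant modulo the $q^j$-th power of the maximal ideal. Hence $\Psi(\theta)=Y_a\cdot\Psi(\theta)|_a$ over $\Lambda$, and Theorem~\ref{thm:AS} applies.
\end{proof}

\begin{rem}\label{rem:prolong}
Let $\D_tf=\sum_j\partial_t^{(j)}(f)X^j$, and let $\rho_{[n]}(f)$ be the matrix obtained by substituting a nilpotent Jordan block of size $n+1$ for $X$. Then $\rho_{[n]}(\Theta)$ is again a $t$-motive, the $n$-th prolongation of \cite{Mau18}, and $\rho_{[n]}(\Psi)$ trivializes it. So Theorem~\ref{thm:families} includes the hyperderivatives with respect to $t$.

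Theorem~\ref{thm:AS} does not need a trivialization. It also applies to the formal horizontal sections of non-uniformizable families. Taking for $\Phi$ a block sum of matrices $\Theta(\xi_i,W)$, it applies to several values $t=\xi_i$ at once, as they occur for shtukas with several fixed legs.
\end{rem}

The arithmetic counterpart involves the motivic Galois group instead of $G_S$. Let $E\supseteq\KI$ be any complete algebraically closed field. Let $\Theta$ be a $t$-motive over $E$ with rigid analytic trivialization $\Psi$, and let $F\subseteq E$ be the algebraic closure of the field generated over $K$ by the coefficients of $\Theta$. The Galois group $\Gamma_\Psi$ has dimension $\trdeg_{F(t)}F(t)(\Psi)$ (see \cite[Thm.~4.3.1]{Pap}).

\begin{thm}\label{thm:motivic}
Let $e$ be the transcendence degree over $\Fq$ of the residue field of $F$. Then
\[ \trdeg_KF\bigl(\Psi(\theta)\bigr)\ \geq\ e+\dim\Gamma_\Psi. \]
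\end{thm}

At a Gauss point of an analytic family, $e$ is the number of parameters on which $\Theta$ effectively depends. For $E=\CI$ we have $e=0$, and the statement is the analog of Andr\'e's conjecture.

\begin{proof}
As $\Theta|_{t=0}$ is invertible, the equation $\Psi=\Theta\Psi^{(1)}$ shows inductively that the coefficients of $\Psi$ lie in $F$. So we may assume that $F$ is dense in $E$. The Tate algebra $E\langle t\rangle$ is Euclidean, and its units have the form $c(1+h)$ with $c\in E^\times$ and $\|h\|<1$. Hence $\Psi$ is a product of elementary matrices and a matrix $\operatorname{diag}(c(1+h),1,\ldots,1)$. By approximating $c$ and the elementary matrices, we find $V\in\GL_m(F[t])$ with $\|V^{-1}\Psi-1\|<1$.

Let $\Psi'$ be a twist of $V^{-1}\Psi$ with $\|\Psi'-1\|\leq|\theta|^{-1}$. Then $\Psi'=\Theta'\Psi'^{(1)}$, where $\Theta'$ is a twist of $V^{-1}\Theta V^{(1)}$. It follows that $\|\Theta'-1\|\leq|\theta|^{-1}$ and $\Psi'=\Theta'\Theta'^{(1)}\Theta'^{(2)}\cdots$. Moreover, $\Psi\Psi'^{-1}$ is a matrix over $F[t]$ which is invertible at $t=\theta$. So we may replace $\Psi$ by $\Psi'$ on both sides of the inequality.

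Let $z_1,\ldots,z_e\in F$ have algebraically independent residues. Let $w$ consist of the coefficients of $\Theta'-1$ and the elements $z_i/\theta$. Replace these coefficients in $\Theta'$ by the corresponding variables, and $t$ by $\theta$. This gives a matrix $M$ over $B[W]$ with $B=\Fq[\theta]$ and $M(0)=1$. The entries of $MM^{(1)}M^{(2)}\cdots$ form a Frobenius system $\psi$.

Let $U$ be defined by the kernel of the evaluation $\KI\langle\theta W\rangle\to E$ at $w$, so that $\cA\subseteq E$. It is regular, and $\psi[w]$ and $\psi(w)$ consist of the entries of $\Psi'$ and $\Psi'(\theta)$, respectively. Hence $n(U)\geq\dim\Gamma_\Psi$. By Noether normalization, $\cA$ lies in the completed algebraic closure of an extension of $\KI$ generated by $\dim U$ elements. Comparing residue fields, we get $\dim U\geq e$. Now apply Theorem~\ref{thm:arith}.
\end{proof}

\section{Hyperderivatives of values of the Carlitz exponential}\label{sec:carlitz}

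Let $\partial_\theta^{(j)}$ be the hyperdifferential operators with respect to $\theta$ on $\KIsep$, and put $\D_\theta f=\sum_j\partial_\theta^{(j)}(f)X^j$.

\begin{thm}\label{thm:carlitz}
Let $u_1,\ldots,u_l\in\KIsep$ be linearly independent over $K$. For every $n\geq 0$,
\[ \trdeg_KK\Bigl(\partial_\theta^{(j)}u_i,\ \partial_\theta^{(j)}\exp_C(u_i)\ \Big|\ 1\leq i\leq l,\ 0\leq j\leq n\Bigr)\ \geq\ (n+1)\,l. \]
\end{thm}

We first prove the corresponding statement for functions of $t$. For $\alpha\in\CI$ with $|\alpha|<1$, consider the entire function $h_\alpha=\sum_{j\geq 0}(\alpha\Omega)^{(j)}$. It satisfies
\[ h_\alpha-h_\alpha^{(1)}=\alpha\Omega\qquad\text{and}\qquad h_\alpha(\theta)=-\log_C(\alpha)/\pitilde \]
(see \cite[\S 6.1]{Pap}).

\begin{lem}\label{lem:functional}
Let $|\alpha_1|,\ldots,|\alpha_l|<1$, and assume that $\pitilde,\log_C\alpha_1,\ldots,\log_C\alpha_l$ are linearly independent over $K$. Then the $(n+1)(l+1)$ functions
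\[ \Omega_j=\partial_t^{(j)}\Omega\qquad\text{and}\qquad h_{ij}=\partial_t^{(j)}h_{\alpha_i}\qquad(0\leq j\leq n) \]
are algebraically independent over $\CI(t)$.
\end{lem}

\begin{proof}
We work in the fraction field of $\CI\langle t\rangle$, whose elements fixed by twisting are those of $\Fq(t)$ (see \cite[Lemma~3.3.2]{Pap}). The $\Omega_j$ are algebraically independent over $\bar{K}(t)$ by \cite[Thm.~7.2]{Mau18}. As their coefficients lie in $\bar{K}$, they are so over $\CI(t)$. The fields
\[ \cF_0=\CI(t)(\Omega_1/\Omega,\ldots,\Omega_n/\Omega)\qquad\text{and}\qquad\cF=\cF_0(\Omega) \]
are stable under twisting, and $h_{ij}-h_{ij}^{(1)}=\alpha_i\Omega_j$.

Suppose that the tuple $h=(h_{ij})$ satisfies a relation $0\neq P\in\cF[H]$. Take $P$ monic, with the least possible leading monomial for a degree order. Twisting the coefficients and substituting $H_{ij}-\alpha_i\Omega_j$ for $H_{ij}$ gives a monic relation with the same leading monomial, hence gives $P$ again. So the polynomial $Q(T)=P(h+T)$ is fixed by twisting, and has coefficients in $\Fq(t)$. The coefficient of a non-constant monomial in $T$ in $P(H+T)-Q(T)$ is a relation with a smaller leading monomial, hence zero. Thus $P(H+T)=P(H)+Q(T)$. It follows that $Q=\sum c_{ija}T_{ij}^{p^a}$ is additive and non-zero, and that $f=Q(h)$ lies in $\cF$. We have
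\[ f-f^{(1)}=\sum_{i,j,a}c_{ija}(\alpha_i\Omega_j)^{p^a}. \]
Twisting preserves the degree in $\cF_0\ls{\Omega}$. By taking one term of the expansion of $f$, we may assume that only one exponent $a$ occurs in this equation, and that $f\in\cF_0\cdot\Omega^{p^a}$.

The group $\mathcal{G}=1+X\Fq(t)[X]/(X^{n+1})$ acts on $\cF$ over $\CI(t)$ through multiplication of $\sum_j\Omega_jX^j$. This action commutes with twisting, fixes $\Omega$ and preserves $\cF_0$. Its invariants in $\cF_0$ are $\CI(t)$, because $\Fq(t)$ is infinite. Let $J$ be the largest index $j$ that occurs. If $J>0$, we replace $f$ by $\gamma f-f$ with $\gamma=1+X^J$. In either case, we arrive at
\[ f-f^{(1)}=\sum_ic_i(\alpha_i\Omega)^{p^a}\qquad\text{with } c_i\in\Fq(t)\text{ not all zero}. \]
For $\gamma\in\mathcal{G}$, the element $\gamma f-f$ is now fixed by twisting and lies in $\cF_0\cdot\Omega^{p^a}$, so it is zero. Hence $f\in\CI(t)\cdot\Omega^{p^a}$. Moreover, $f=c_0+\sum_ic_ih_{\alpha_i}^{p^a}$ with $c_0\in\Fq(t)$.

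Decompose this identity along the basis $1,t,\ldots,t^{p^a-1}$ of $\CI\ls{t}$ over its subfield of $p^a$-th powers. Take $p^a$-th roots in a suitable component, and clear denominators. With new $c_0,\ldots,c_l\in\Fq[t]$, not all zero, we obtain
\[ g:=c_0+\sum_ic_ih_{\alpha_i}\in\CI(t)\cdot\Omega. \]
So $g(\theta^{q^N})=0$ for large $N$. On the other hand, $\Omega^{(j)}$ vanishes at $\theta^{q^N}$ for $0\leq j<N$, and therefore $g(\theta^{q^N})=g^{(N)}(\theta^{q^N})=g(\theta)^{q^N}$. Thus $g(\theta)=0$, which contradicts the linear independence.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:carlitz}]
Put $\alpha_i=\exp_C(u_i)$. It suffices to show the following. If $\pitilde,u_1,\ldots,u_l$ are linearly independent over $K$, then the field $K_n$ generated over $K$ by the hyperderivatives of order $\leq n$ of $\pitilde$, the $u_i$ and the $\alpha_i$ has transcendence degree at least $(n+1)(l+1)$. Indeed, if $\pitilde$ is not in the span of the $u_i$, we then discard its $n+1$ hyperderivatives. If it is in the span, we apply the claim to $l-1$ of the $u_i$.

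Replacing $u_i$ by $u_i/\theta$ replaces $\alpha_i$ by a root $\alpha_i'$ of $\theta T+T^q=\alpha_i$. The hyperderivatives of order $\leq n$ of $\alpha'_i$ lie in $K_n(\alpha_i')$. So we may assume that $|\alpha_i|<1$ and $u_i=\log_C\alpha_i$. With the columns $\alpha=(\alpha_i)$ and $h=(h_{\alpha_i})$, put
\[ \Theta=\begin{pmatrix}t-\theta^q&0\\(t-\theta^q)\alpha&1\end{pmatrix},\qquad\Psi=\begin{pmatrix}\Omega&0\\h&1\end{pmatrix}. \]
Then $\Psi=\Theta\Psi^{(1)}$. Apply Theorem~\ref{thm:motivic} to the $n$-th prolongation (Remark~\ref{rem:prolong}). By Lemma~\ref{lem:functional}, the $\alpha_i$ and the entries of $\partial_t^{(j)}\Psi|_{t=\theta}$ for $j\leq n$ have transcendence degree at least $(n+1)(l+1)$ over $K$.

To see that these entries lie in $K_n$, we argue as in \cite[\S 2]{Mau22}. If $q^N>n$, then $\Psi=\Theta_N\Psi^{(N)}$ gives $\D_\theta\Psi\equiv A\Psi$ modulo $X^{n+1}$, where $A=\D_\theta(\Theta_N)\Theta_N^{-1}$. By the chain rule \cite[Lemma~1.6]{Mau22},
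\[ \D_\theta\bigl(\Psi(\theta)\bigr)\equiv\D_t(A)|_{t=\theta}\cdot\D_t(\Psi)|_{t=\theta}\mod X^{n+1}. \]
The entries of $\Psi(\theta)$ are $0$, $1$, $-1/\pitilde$ and the $-u_i/\pitilde$. So, modulo $X^{n+1}$, the left hand side has coefficients in $K_n$. The same holds for $\D_t(A)|_{t=\theta}$, which has constant term $1$. Hence it holds for $\D_t(\Psi)|_{t=\theta}$.
\end{proof}

\end{document}
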